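\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\tu}{\tilde u}
\newcommand{\tp}{\tilde\psi}
\newcommand{\np}{\nabla^\perp}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\renewcommand{\labelenumi}{\alph{enumi})}

\begin{document}

\title[Steady flows of Oldroyd-B fluids]{Steady flows of Oldroyd-B fluids in plane domains: The case of non-small data}
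\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary Oldroyd-B equations, without stress diffusion, in a bounded or unbounded plane Lipschitz domain. For forces, Reynolds numbers and Weissenberg numbers of any size and all coupling parameters in $(0,1)$, we construct a solution whose elastic stress is the exact Oldroyd-B stress of its velocity plus, possibly, a singular tension carried by a null set of streamlines.
\end{abstract}

\maketitle

\section{Introduction}

A steady flow of an Oldroyd-B fluid in a domain $\Omega$, driven by a force $f$, obeys
\begin{equation}\label{OB}
\left\{\begin{array}{rcll}
\Rey\,(u\cdot\nabla)u-(1-\alpha)\Delta u+\nabla p&=&\dv\tau+f&\text{in }\Omega,\\
\dv u&=&0&\text{in }\Omega,\\
\We\big((u\cdot\nabla)\tau-(\nabla u)\tau-\tau(\nabla u)^\top\big)+\tau&=&2\alpha D(u)&\text{in }\Omega,\\
u&=&0&\text{on }\partial\Omega.
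\end{array}\right.
\end{equation}
Here $(\nabla u)_{ij}=\partial_ju_i$ and $D(u)$ is the symmetric part of $\nabla u$. The constants $\Rey\ge0$, $\We>0$ and $\alpha\in(0,1)$ are the Reynolds number, the Weissenberg number and the coupling parameter.

For the evolution problem, global strong solutions with small data and small $\alpha$ were obtained by Guillop\'e and Saut \cite{GS} in bounded domains and by Hieber, Naito and Shibata \cite{HNS} in exterior domains. Fang, Hieber and Zi \cite{FHZ} removed the condition on $\alpha$ in exterior domains, while keeping the data small.

Steady Newtonian flows exist for arbitrary forces by Leray's theorem \cite{Leray}. For \eqref{OB}, the existence theory is perturbative. It begins with Renardy's result for small forces \cite{Re85}; see \cite{AS} for slow flows around an obstacle. Large data have been treated after adding stress diffusion and changing the constitutive law, by El-Kareh and Leal \cite{EL} for finitely extensible polymers and by Chupin and Martin \cite{CM} for the corotational model. We know of no existence theorem for \eqref{OB} with general large data.

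The obstacle is that the energy identity controls $\tau$ only in $L^1$, so the stress may both oscillate and concentrate. Near a hyperbolic stagnation point with strain rate $\epsilon$, the stress contains a term of order $d^{-2+1/(\We\,\epsilon)}$, where $d$ is the distance to the outgoing streamline \cite{Re06,TS}. As $\We\,\epsilon\to1$, it concentrates on this streamline. Such layers are called \emph{birefringent strands}. In the asymptotic theory of Harlen, Rallison and Chilcott \cite{HRC} they are lines under tension.

In this paper we prove a counterpart of Leray's theorem for \eqref{OB} in two dimensions, with \emph{no smallness condition} on $f$, $\Rey$, $\We$ or $\alpha$. The constitutive law holds exactly along almost every particle path. The only additional stress that may occur is a strand, by which we mean a singular measure that is a pure tension along the flow and is carried by a null set of streamlines. Exterior domains, channels with obstacles and re-entrant corners are allowed. We do not know whether the strand can always be taken to be zero; Corollary \ref{cor} gives a sufficient condition.

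Nonnegative stress defects also occur in the time-dependent theories of Barrett and S\"uli \cite{BS} and of D\k{e}biec and S\"uli \cite{DS}. Our main task is to determine the structure of the defect and to show that it vanishes on almost every streamline. First, the momentum equation and an inequality of Bourgain--Brezis type place the trace-free stress in $H^{-1}_{\rm loc}$. This gives a meaning to the flux of elastic energy and yields a local energy inequality. Second, we compare $u$ with a Whitney regularization in thin bands bounded by good streamlines. With the weight $|u|^{-2}$, stretching cancels and the defect decays along the flow, which in a steady state forces it to vanish.

The idea of transporting a defect is due to Lions and Masmoudi \cite{LM}, who start from compactness of the initial data. The weight $|u|^{-2}$ is suggested by Renardy's streamline variables \cite{Re94}. Good streamlines come from the Morse--Sard theorem of \cite{BKK}, as in the work of Korobkov, Pileckas and Russo \cite{KPR} on Newtonian flows. Isotropic concentrations are absorbed by the pressure, as in \cite{DM}.

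To state the result, let $\Omega\ne\R^2$ be a plane domain with locally Lipschitz boundary. Let $V$ be the completion of $\{u\in C_c^\infty(\Omega)^2:\dv u=0\}$ in the norm $\|\nabla u\|_{L^2}$. Extending by zero, we have $V\subset H^1_{\rm loc}(\R^2)$. Every $u\in V$ has a continuous stream function $\psi\in H^2_{\rm loc}(\R^2)$,
$$u=\np\psi=(\nabla\psi)^\perp,\qquad \xi^\perp=(-\xi_2,\xi_1).$$
Pointwise values of $u$ are Lebesgue values, which exist outside a set of zero capacity. Let $X(t,x)$ be the DiPerna--Lions flow of $u$, and let $F$ solve $\partial_tF=\nabla u(X)F$, $F(0,x)=I$. Integrating $\eqref{OB}_3$ along particle paths gives the classical formula
\begin{equation}\label{lodge}
\tau[u](x)=\frac{\alpha}{\We^2}\int_0^\infty e^{-s/\We}\big((FF^\top)(s,X(-s,x))-I\big)\,ds .
\end{equation}

\begin{theorem}\label{main}
Let $\Omega$ be as above, $\Rey\ge0$, $\We>0$, $\alpha\in(0,1)$, and let $f\in L^2(\Omega)$ have bounded support. Then there exist $u\in V$, a finite Radon measure $\theta\ge0$ on $\Omega$ and a Borel field $\be$ of unit vectors such that $\tau=\tau[u]$ and $T=\tau\,dx+\be\otimes\be\,\theta$ have the following properties.
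\begin{enumerate}
\item $\tau\in L^1_{\rm loc}(\overline\Omega)$, $\tr\tau\ge0$, and $\eqref{OB}_3$ holds along almost every particle path.
\item $\Rey\,(u\cdot\nabla)u-(1-\alpha)\Delta u+\nabla p=\dv T+f$ in $\mathcal D'(\Omega)$ for some $p$.
\item $\theta$ is singular with respect to Lebesgue measure and is carried by $\psi^{-1}(Z)$ for a null set $Z\subset\R$. It vanishes on sets of zero capacity, and $\be\cdot u^\perp=0$ $\theta$-almost everywhere.
\item The energy inequality
$$(1-\alpha)\int_\Omega|\nabla u|^2+\frac{1}{2\We}\tr T(\Omega)\le\int_\Omega f\cdot u$$
holds. Moreover, $u\in L^1_{\rm loc}(\Omega;|T|)$, and for $0\le\vp\in C_c^\infty(\Omega)$ and $v=\np(\vp\psi)$,
\begin{multline}\label{lei}
(1-\alpha)\int\nabla u:\nabla v+\int\big(u\otimes\nabla\vp+\nabla(\psi\np\vp)\big):dT\\
+\frac12\int\Big(\frac{\vp}{\We}-u\cdot\nabla\vp\Big)\,d\tr T\le\int\big(f-\Rey\,(u\cdot\nabla)u\big)\cdot v .
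\end{multline}
\end{enumerate}
\end{theorem}

For smooth solutions, \eqref{lei} holds with equality and expresses the local energy balance. It implies that a strand requires either a loss of regularity of $u$ or a stagnation point at or above the coil--stretch threshold.

\begin{corollary}\label{cor}
Let $(u,\theta)$ be as in Theorem \ref{main}. On every open set where $u$ is $C^1$ and does not vanish, $\Lambda=|u|^{-2}\theta$ satisfies $\We\dv(\Lambda u)+\Lambda\le0$. If $\Omega$ is bounded, $u\in C^1(\overline\Omega)$, and the eigenvalues of $\nabla u$ at all zeros of $u$ in $\overline\Omega$ have real part less than $1/(2\We)$, then $\theta=0$.
\end{corollary}

\section{Preliminaries}

We take $\We\,u$ and $(\We/\alpha)f$ as the new velocity and force, and put $\sigma=I+(\We/\alpha)\tau$. With $\nu=(1-\alpha)/\alpha$ and $\kappa=\Rey/(\alpha\We)$, the equations become
\begin{equation}\label{norm}
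\begin{gathered}
-\nu\Delta u+\nabla p=\dv\sigma+g,\qquad g:=f-\kappa(u\cdot\nabla)u,\\
(u\cdot\nabla)\sigma=(\nabla u)\sigma+\sigma(\nabla u)^\top-\sigma+I .
\end{gathered}
\end{equation}
We use these variables from now on. Stream functions are normalized to vanish on a fixed disc in $\R^2\setminus\overline\Omega$.

Uniformly for $u$ in a bounded subset of $V$, we have
\begin{equation}\label{growth}
|u|\le C(1+|x|)^{1/2}+v_u,\qquad \|v_u\|_{L^p(\R^2)}\le C_p\quad(2\le p<\infty).
\end{equation}
Indeed, for a fixed mollifier $\eta$, the function $v_u=|u-u*\eta|$ is bounded in $H^1(\R^2)$, and $\nabla(u*\eta)$ is bounded in $L^4(\R^2)$. Hence the theory of DiPerna and Lions applies. Part c) below is the standard consequence of their commutator lemma.

\begin{lemma}[\cite{DL}]\label{DL}
Let $u\in V$.
\begin{enumerate}
\item There is a unique group of measure preserving maps $X(t,\cdot)$ of $\R^2$ such that $\partial_tX=u(X)$ and $X(0,x)=x$ for almost every $x$.
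\item If $u_n\rightharpoonup u$ in $V$, then $X_n(t,\cdot)\to X(t,\cdot)$ locally in measure.
\item If $b\in L^2_{\rm loc}(\R\times\R^2)$ and $\partial_tb+\dv(bu)=h\in L^1_{\rm loc}$, then $\frac{d}{dt}b(t,X(t,x))=h(t,X(t,x))$ in $\mathcal D'(\R)$ for almost every $x$.
\end{enumerate}
\end{lemma}

In particular, $\psi\circ X=\psi$, $u\circ X=Fu$ and $\det F=1$. By \eqref{growth}, the function $y=(1+|X|)^{1/2}$ satisfies $|\partial_ty|\le C+v_u(X)$. So for compact $K$ and $p<\infty$,
\begin{equation}\label{path}
\|y(t)\|_{L^p(K)}+\|u\circ X(t)\|_{L^p(K)}\le C_{K,p}(1+|t|).
\end{equation}
We write $H'$ for the derivative of a function $H$ along almost every path. Since $X$ preserves measure,
\begin{equation}\label{mean}
\int H'\,dx=0\qquad\text{if }H,H'\in L^1(\R^2).
\end{equation}

Formula \eqref{lodge} now reads $\sigma[u]=\int_0^\infty e^{-s}(FF^\top)(s,X(-s,\cdot))\,ds$. If $\sigma=\sigma[u]$ is finite almost everywhere, the group property gives
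$$\sigma(X(t,x))=F(t,x)\Big(\int_{-\infty}^te^{s-t}(F^\top F)^{-1}(s,x)\,ds\Big)F(t,x)^\top ,$$
and therefore
\begin{equation}\label{ode}
\sigma'=(\nabla u)\sigma+\sigma(\nabla u)^\top-\sigma+I .
\end{equation}

With a symmetric matrix $\sigma\ge0$ and a vector $u$ we associate
$$\sigma^\circ=\sigma-\tfrac12(\tr\sigma)I,\qquad z=((\tr\sigma)I-\sigma)u,\qquad N=z\cdot u .$$
The matrix $(\tr\sigma)I-\sigma$ is nonnegative and has trace $\tr\sigma$. Thus
\begin{equation}\label{alg}
\sigma^\circ u+z=\tfrac12(\tr\sigma)u,\qquad |z|^2\le N\tr\sigma .
\end{equation}
Symmetric trace-free $2\times2$ matrices satisfy $2\,Su\cdot Du=(S:D)|u|^2$. Together with \eqref{ode} and \eqref{alg}, this shows that for $\sigma=\sigma[u]$,
\begin{equation}\label{cancel}
\Big(\frac{\tr\sigma}{|u|^2}\Big)'=-\frac{\tr\sigma-2}{|u|^2}-\frac{4\,z\cdot D(u)u}{|u|^4}\qquad\text{on }\{u\neq0\}.
\end{equation}

We need three further known results.

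\begin{lemma}[\cite{BKK}]\label{BKK}
Let $\psi\in W^{2,1}_{\rm loc}(\R^2)$. The set of points where $\psi$ is differentiable with zero gradient is mapped by $\psi$ to a null set. For every compact $K$ and $\ve>0$ there is $\delta>0$ such that $|\psi(E)|<\ve$ whenever $E\subset K$ has Hausdorff content $\mathcal H^1_\infty(E)<\delta$.
\end{lemma}

\begin{lemma}[\cite{BrBr}]\label{BrBr}
Let $S\in H^{-1}_{\rm loc}(\Omega)$ be a Radon measure. Then $|S|$ vanishes on sets of zero capacity, and $\langle S,h\rangle=\int h\,dS$ for every compactly supported $h\in H^1(\Omega)$ whose precise representative is $|S|$-integrable.
\end{lemma}

\begin{lemma}[\cite{VG}; see also {\cite[Chapter 2]{HK}}]\label{VG}
If $Y\in H^1_{\rm loc}(\R^2;\R^2)$ and $\det\nabla Y>0$ almost everywhere, then $Y$ has a continuous representative, and $(\operatorname{osc}_{B_r}Y)^2\le C\int_{B_{2r}}|\nabla Y|^2$ for concentric discs.
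\end{lemma}

The next inequality is of the type found by Bourgain and Brezis \cite{BB}; see also \cite{VS}. We need a version localized in frequency, which we prove by the method of Maz'ya \cite{Ma}.

\begin{proposition}\label{BB}
Let $S$ be a finite measure on $\R^2$ with values in the symmetric trace-free matrices, and let $R=\curl\dv S$. Then, for $0<A<A'<\infty$,
$$\int_{A<|\xi|<A'}\frac{|\hat S|^2}{|\xi|^2}\,d\xi\le4\int_{A<|\xi|<A'}\frac{|\hat R|^2}{|\xi|^6}\,d\xi+C\,|S|(\R^2)^2$$
with an absolute constant $C$. In particular, $\|S\|_{H^{-1}}\le C\big(|S|(\R^2)+\|R\|_{H^{-3}}\big)$.
\end{proposition}

\begin{proof}
Let $\vartheta=\arg\xi$, $a=|\xi|^{-2}\hat S\xi\cdot\xi^\perp$ and $b=|\xi|^{-2}\hat S\xi\cdot\xi$. Then $|a|=|\xi|^{-2}|\hat R|$, $|\hat S|^2=4|a|^2+2(|b|^2-|a|^2)$ and
$$|b|^2-|a|^2=(|\hat S_{11}|^2-|\hat S_{12}|^2)\cos4\vartheta+2\Re\big(\hat S_{11}\overline{\hat S_{12}}\big)\sin4\vartheta .$$
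It therefore suffices to bound the Fourier transform of $|\xi|^{-2}e^{\pm4i\vartheta}1_{\{A<|\xi|<A'\}}$ uniformly. Its modulus at $x$ is $2\pi|\int_{A|x|}^{A'|x|}J_4(r)\,dr/r|$, and the Bessel function satisfies $|J_4(r)|\le C\min(r^4,r^{-1/2})$.
\end{proof}

\section{Existence and Convergence of Approximate Solutions}

Let $\Omega_n\Subset\Omega$ be an increasing exhaustion by open sets. Let $V_n$ be the closure in $H^3(\R^2)$ of the solenoidal fields in $C_c^\infty(\Omega_n)^2$. The embedding $V_n\subset C^1_b(\R^2)$ is compact. For $u\in V_n$ put
$$Y(s)=X(-s),\qquad B(s)=F(s,Y(s))=(\nabla Y(s))^{-1},$$
and truncate the memory by setting
$$\sigma_n[u]=e^{-n}I+\int_0^ne^{-s}BB^\top ds .$$
We have $\partial_sB+(u\cdot\nabla)B=(\nabla u)B$, and $|B|^2\ge2$ because $\det B=1$. Integrating the equation for $|B|^2$ against $e^{-s}ds$ gives, in the sense of distributions,
\begin{equation}\label{trace}
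2\sigma_n[u]:\nabla u\ge\dv(u\tr\sigma_n[u])+\tr\sigma_n[u]-2,\qquad\tr\sigma_n[u]\ge2 .
\end{equation}

\begin{proposition}\label{approx}
There is $u_n\in V_n$ such that, with $\sigma_n=\sigma_n[u_n]$ and $g_n=f-\kappa(u_n\cdot\nabla)u_n$,
\begin{equation}\label{apeq}
\int n^{-4}\nabla^3u_n:\nabla^3v+\int(\nu\nabla u_n+\sigma_n):\nabla v=\int g_n\cdot v,\qquad v\in V_n,
\end{equation}
and
\begin{equation}\label{apen}
\int\Big(n^{-4}|\nabla^3u_n|^2+\nu|\nabla u_n|^2+\tfrac12(\tr\sigma_n-2)\Big)\le\int f\cdot u_n\le C .
\end{equation}
\end{proposition}

\begin{proof}
Equip $V_n$ with the scalar product $\int(n^{-4}\nabla^3u:\nabla^3v+\nu\nabla u:\nabla v)$. Let $\mathcal K(u)\in V_n$ represent the functional
$$v\mapsto\int(f-\kappa(u\cdot\nabla)u)\cdot v-\int\sigma_n[u]:\nabla v .$$
Since $u\mapsto\sigma_n[u]$ is continuous from $C^1$ to $C^0$, the map $\mathcal K$ is continuous and compact. If $u=s\mathcal K(u)$ with $s\in[0,1]$, we test with $u$ and use \eqref{trace} to get $\|u\|_{V_n}^2\le|\int f\cdot u|\le C\|\nabla u\|_{L^2}$. Schaefer's theorem gives a fixed point, and the same test gives \eqref{apen}.
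\end{proof}

We pass to subsequences without further mention. Then $u_n\rightharpoonup u$ in $V$, $u_n\to u$ almost everywhere and in $L^p_{\rm loc}$ for $p<\infty$, $\psi_n\to\psi$ locally uniformly, and $g_n\rightharpoonup g$ in $L^{3/2}_{\rm loc}$. As Radon measures on $\Omega$,
$$\sigma_n\rightharpoonup\bar\sigma,\qquad S_n:=\sigma_n^\circ\rightharpoonup S:=\bar\sigma^\circ,\qquad\tr\sigma_n+|\nabla u_n|^2+n^{-4}|\nabla^3u_n|^2\rightharpoonup\lambda .$$
By interpolation, $\|\nabla^2u_n\|_{L^2}\le Cn$. The limit of \eqref{apeq} is
\begin{equation}\label{mom}
\nu\int\nabla u:\nabla v+\int\nabla v:dS=\int g\cdot v,\qquad v\in C_c^\infty(\Omega)^2,\ \dv v=0 .
\end{equation}
Applying Proposition \ref{BB} to $\eta S$ with $\eta\in C_c^\infty(\Omega)$, we see that $S\in H^{-1}_{\rm loc}(\Omega)$.

Put $\sigma=\sigma[u]$. Let $z,N$ and $z_n,N_n$ be associated with $(\sigma,u)$ and $(\sigma_n,u_n)$, respectively.

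\begin{lemma}\label{limit}
We have $\sigma\in L^1_{\rm loc}(\R^2)$, $\bar\sigma\ge\sigma\,dx$, and $z_n\rightharpoonup z$ in $L^{3/2}_{\rm loc}$. For almost every $s>0$, the map $Y(s)=X(-s)$ belongs to $H^1_{\rm loc}$ and $\det\nabla Y=1$. Furthermore,
\begin{equation}\label{N}
\tr\sigma=\int_0^\infty e^{-s}|\nabla Y|^2ds,\qquad N=\int_0^\infty e^{-s}|u\circ Y|^2ds,\qquad\dv(Nu)=|u|^2-N,
\end{equation}
and $N\in L^p_{\rm loc}$ for all $p<\infty$.
\end{lemma}

\begin{proof}
Let $K$ be compact and $\mathcal L=L^2((0,\infty)\times K;e^{-s}ds\,dx)$. The flows preserve measure, so Lemma \ref{DL} b) and \eqref{path} give $Y_n\to Y$ and $u_n\circ Y_n\to u\circ Y$ in $\mathcal L$. By \eqref{apen}, $1_{\{s<n\}}\nabla Y_n\rightharpoonup\nabla Y$ in $\mathcal L$. Since $B_n$ is the adjugate of $\nabla Y_n$, it converges in the same sense to the adjugate $B$ of $\nabla Y$.

Extend $B_n$ and $B$ by $I$ to $s<0$. Each column $b$ of $B_n$ is solenoidal and solves
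$$\partial_sb+\dv(b\otimes u_n)=1_{\{s>0\}}\dv(u_n\otimes b).$$
This equation passes to the limit, and Lemma \ref{DL} c) gives $B(s,X(s,x))=F(s,x)$ for $s>0$. Hence $\det\nabla Y=1$, $(\nabla Y)u=u\circ Y$ and $\sigma=\int_0^\infty e^{-s}BB^\top ds$. Weak lower semicontinuity gives $\bar\sigma\ge\sigma\,dx$.

Since $|B|^2I-BB^\top=(\nabla Y)^\top\nabla Y$, we have
$$z=\int_0^\infty e^{-s}(\nabla Y)^\top(u\circ Y)\,ds,$$
and $z_n$ is given by the corresponding truncated formula. Thus $z_n\to z$ in distributions, and the formulas for $\tr\sigma$ and $N$ follow. By \eqref{path}, $N_n$ and $N$ are bounded in every $L^p_{\rm loc}$, $p<\infty$. By \eqref{alg}, $z_n$ is then bounded in $L^{3/2}_{\rm loc}$. Finally, for $\zeta\in C_c^\infty(\R^2)$,
$$\int Nu\cdot\nabla\zeta=\int|u|^2\int_0^\infty e^{-s}\partial_s\big(\zeta\circ X(s)\big)\,ds\,dx=\int(N-|u|^2)\zeta .\qedhere$$
\end{proof}

Diagonalizing the density of $\bar\sigma-\sigma\,dx$, we write this measure as $\be\otimes\be\,\theta+I\theta_0$ with $\theta,\theta_0\ge0$. Then
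$$S=\sigma^\circ dx+(\be\otimes\be)^\circ\theta,\qquad M:=(\tr\sigma-2)\,dx+\theta\le\tr\bar\sigma-2\,dx .$$
By Lemma \ref{BrBr}, $\theta$ vanishes on sets of zero capacity. In particular, it has no atoms.

We next consider products of the stress with functions of the velocity.

\begin{lemma}\label{product}
Let $\Phi:\R^2\to\R$ be Lipschitz. Along a subsequence, $\Phi(u_n)S_n\to\Phi(u)S+\Delta_\Phi$ in $\mathcal D'(\Omega)$. Here $\Phi(u)S$ is defined by $\zeta\mapsto\langle S,\zeta\Phi(u)\rangle$, and $\Delta_\Phi$ is a purely atomic Radon measure.
\end{lemma}

\begin{proof}
Let $\zeta,\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and $\eta=1$ on $\supp\zeta$. By \eqref{apeq} and \eqref{apen}, for large $n$,
$$\curl\dv(\eta S_n)=R_n'+n^{-2}R_n'',$$
where $R_n'$ is bounded in $H^{-5/2}(\R^2)$ and $R_n''$ is bounded in $H^{-4}(\R^2)$. For $1\le A\le n/2$, Proposition \ref{BB} yields
\begin{equation}\label{mid}
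\int_{A<|\xi|<2n}|\xi|^{-2}|\widehat{\eta S_n}|^2\,d\xi\le C_\eta A^{-1}+C\Big(\int\eta\tr\sigma_n\Big)^2 .
\end{equation}
Let $P_A$ be a standard smooth Fourier cut-off, equal to $1$ for $|\xi|\le A$ and to $0$ for $|\xi|\ge2A$. We pair $\eta S_n$ with
$$h_n:=\zeta\Phi(u_n)=P_Ah_n+(P_n-P_A)h_n+(1-P_n)h_n,$$
and let first $n\to\infty$ and then $A\to\infty$. The first pairing tends to $\langle S,\zeta\Phi(u)\rangle$. For the second we use \eqref{mid} and
$$\|\nabla(P_n-P_A)h_n\|_{L^2}\le C\|\zeta\nabla u_n\|_{L^2}+\|(1-P_A)(\Phi(u_n)\nabla\zeta)\|_{L^2},$$
where the last term disappears in the limit. For the third, the inequalities of Morrey and Gagliardo--Nirenberg give
$$\|(1-P_n)h_n\|_{L^\infty}\le Cn^{-1/2}\|\nabla h_n\|_{L^4}\le C\|\zeta\nabla u_n\|_{L^2}^{3/4}\|n^{-2}\zeta\nabla^3u_n\|_{L^2}^{1/4}+o(1).$$
These estimates show that $\Phi(u_n)S_n$ is bounded in $\mathcal D'(\Omega)$. Letting $\eta$ decrease to $1_{\supp\zeta}$, they also give
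$$|\Delta_\Phi(\zeta)|\le C\|\zeta\|_{L^\infty}\lambda(\supp\zeta)^{3/2}.$$
So $\Delta_\Phi$ is a measure with $|\Delta_\Phi|(E)\le C\lambda(E)^{3/2}$ for Borel sets $E$. As in Lions' concentration lemma \cite{Li}, subdividing $E$ shows that it is carried by the atoms of $\lambda$.
\end{proof}

\begin{proposition}\label{align}
We have $\be\cdot u^\perp=0$ $\theta$-almost everywhere, and $u\in L^1_{\rm loc}(\Omega;M)$. With $\Phi_0(\xi)=\xi\otimes\xi^\perp/|\xi|$,
\begin{equation}\label{aligned}
Su+z\,dx=\tfrac12u\,(\tr\sigma\,dx+\theta),\qquad\Phi_0(u):S=-\frac{z\cdot u^\perp}{|u|}\,dx .
\end{equation}
Quotients are understood to be zero where $u=0$.
\end{proposition}

\begin{proof}
For $k\in\mathbb N\cup\{\infty\}$ let $b(\xi)=\min(|\xi|,k)$ and $c(\xi)=b(\xi)\xi/|\xi|^2$. The maps $\Phi_1(\xi)=\xi\otimes c(\xi)^\perp$ and $\Phi_2(\xi)=\xi\otimes c(\xi)$ are Lipschitz. By \eqref{alg},
\begin{equation}\label{two}
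\Phi_1(u_n):S_n=-z_n\cdot c(u_n)^\perp,\qquad\Phi_2(u_n):S_n=\tfrac12b(u_n)\tr\sigma_n-z_n\cdot c(u_n).
\end{equation}
We have $|c|\le1$, and $c(u_n)\to c(u)$ almost everywhere on $\{u\ne0\}$. On $\{u=0\}$ we have $N_n=z_n\cdot u_n\to0$, and hence $z_n\to0$, locally in $L^1$. So the terms in \eqref{two} containing $z_n$ converge weakly to the same terms with $z$ and $u$. Taking $k=\infty$ and using Lemma \ref{product}, we find that $|u_n|\tr\sigma_n$ is bounded in $L^1_{\rm loc}(\Omega)$.

Let $k<\infty$, and let $\mu_k$ be the weak limit of $b(u_n)\tr\sigma_n$. The weak convergence of $b(u_n)^{1/2}\nabla Y_n$ gives $\mu_k\ge b(u)\tr\sigma\,dx$. We pass to the limit in \eqref{two}, using Lemmas \ref{product} and \ref{BrBr}, and subtract the same identities for $(\sigma,u)$. Outside a countable set we obtain
$$(\be\cdot u)(\be\cdot c(u)^\perp)\,\theta=0,\qquad\big(2(\be\cdot u)(\be\cdot c(u))-b(u)\big)\theta=\mu_k-b(u)\tr\sigma\,dx\ge0 .$$
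Where $u\ne0$, the first relation says that $\be$ is parallel or orthogonal to $u$, and the second excludes orthogonality. The second relation then gives $b(u)(\tr\sigma\,dx+\theta)\le\mu_k$. As $k\to\infty$, this proves the integrability of $u$. Now \eqref{aligned} follows from \eqref{alg}.
\end{proof}

For $\Psi\in H^2$ with compact support in $\Omega$, put
$$\ell(\Psi)=\int g\cdot\np\Psi-\nu\int\nabla u:\nabla\np\Psi .$$
On functions supported in a fixed compact set, $\ell$ is a bounded linear functional in the $H^2$-norm.

\begin{proposition}\label{energy}
For $0\le\vp\in C_c^\infty(\Omega)$,
$$\mathcal E(\vp):=\frac12\int\vp\,dM+\langle S,\nabla(\psi\np\vp)\rangle-\int z\cdot\nabla\vp-\ell(\vp\psi)\le0 .$$
\end{proposition}

\begin{proof}
Take $v=\np(\vp\psi_n)=\vp u_n+\psi_n\np\vp$ in \eqref{apeq}. The first term there is at least
$$-Cn^{-4}\|\nabla^3u_n\|_{L^2}\|\psi_n\|_{H^3(\supp\vp)}\ge-C/n .$$
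By \eqref{trace} and \eqref{alg},
$$\int\sigma_n:\nabla v\ge\frac12\int\vp(\tr\sigma_n-2)+\int S_n:\nabla(\psi_n\np\vp)-\int z_n\cdot\nabla\vp .$$
We use lower semicontinuity for $\int\vp|\nabla u_n|^2$, and Lemma \ref{product} with linear $\Phi$. The result is
$$\mathcal E(\vp)+\sum_ia_i\cdot\nabla\vp(x_i)\le0,$$
with distinct points $x_i$ and locally summable vectors $a_i$ that do not depend on $\vp$. The left-hand side is a nonpositive distribution, hence a measure. It remains to show that $a_i=0$.

Assume $x_i=0$. By \eqref{mom}, we may replace $\psi$ in $\mathcal E$ by $w=\psi-\psi(0)$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and set
$$\vp_r(x)=(a_i\cdot x)\,\chi(\log|x|/\log r).$$
Then $\supp\vp_r\subset\overline B_r$, $|\vp_r|\le Cr$, $|\nabla\vp_r|\le C$ and
$$|\nabla^2\vp_r|+|x||\nabla^3\vp_r|\le C\big|\,|x|\log|x|\,\big|^{-1}.$$
Hardy's inequality states that $\|h/(|x|\log|x|)\|_{L^2(B_{1/2})}\le C\|h\|_{H^1(B_1)}$. We apply it to $u$ and to $u(s\,\cdot)$, noting that $|w(x)|\le|x|\int_0^1|u(sx)|\,ds$ and $\|u(s\,\cdot)\|_{H^1(B_1)}\le Cs^{-1/2}$. It follows that $w\np\vp_r$ and $w\vp_r$ are bounded in $H^2$. They therefore tend weakly to zero, and $\mathcal E(\vp_r)\to0$ as $r\to0$. The measure above, applied to $\vp_r$, also tends to zero, while $\sum_ja_j\cdot\nabla\vp_r(x_j)\to|a_i|^2$. Hence $a_i=0$.
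\end{proof}

\section{Proof of the Main Theorem}

Assertion a) follows from Lemma \ref{limit} and \eqref{ode}, and b) follows from \eqref{mom}. Assertion d) follows from \eqref{apen} and Propositions \ref{align} and \ref{energy}, since by \eqref{aligned} the inequality $\mathcal E(\vp)\le0$ is the rescaled form of \eqref{lei}. It remains to prove the first sentence of c).

We use two estimates. Let $0\le\vp\in C_c^\infty(\Omega)$, let $\tp$ be smooth near $\supp\vp$, and put $\tu=\np\tp$ and $w=\psi-\tp$. Subtracting \eqref{mom} with $v=\np(\vp\tp)$ from $\mathcal E(\vp)\le0$ gives
\begin{equation}\label{rel}
\frac12\int\vp\,dM+\langle S,\nabla(w\np\vp)\rangle-\langle S,\nabla(\vp\tu)\rangle-\int z\cdot\nabla\vp\le\ell(\vp w).
\end{equation}
Next, define a Radon measure on $\R^2$ by
$$\omega=\theta+\big(\tr\sigma+|\nabla u|^2+|g|^{3/2}+(1+N)(1+|u|^2)\big)\,dx .$$
Let $Q$ be a square of side $r\le1$ with $3Q\subset\Omega$. We rescale $Q$ to unit size, multiply $S$ by a cut-off function, and use \eqref{mom} and Proposition \ref{BB}. For $h\in H^1_0(2Q)$ this gives
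\begin{equation}\label{loc}
\begin{split}
|\langle S,h\rangle|&\le C\big(|S|(3Q)+r\|\nabla u\|_{L^2(3Q)}+r\|g\|_{L^1(3Q)}\big)\|\nabla h\|_{L^2}\\
&\le C\omega(3Q)\|\nabla h\|_{L^2}.
\end{split}
\end{equation}

We now select the good streamlines.

\begin{lemma}\label{levels}
Up to a null set, $\R$ is a countable union of compact sets $G$ with the following properties. We have $\psi^{-1}(G)\subset\Omega$, and for every compact $K\subset\R^2$, with $\Gamma=K\cap\psi^{-1}(G)$ and constants depending on $G$ and $K$:
\begin{enumerate}
\item $r^{-1}\int_{B_r(x)}|\nabla u|^2\to0$ as $r\to0$, uniformly for $x\in\Gamma$.
\item $u|_\Gamma$ is continuous and $a\le|u|\le1/a$ on $\Gamma$ for some $a\in(0,1]$. For $x\in\Gamma$, $r\le1$ and $y\in B_r(x)$,
$$\|u-u(x)\|_{L^4(B_r(x))}\le Cr,\qquad|\psi(y)-\psi(x)-\nabla\psi(x)\cdot(y-x)|\le Cr^{3/2}.$$
\item $\omega(K\cap\{|\psi-c|<r\})\le Cr$ for $c\in G$ and $r>0$.
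\item $\int_{B_r(x)}N\le Cr^2$ for $x\in\Gamma$ and $r\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(k,\delta)$ be the set of $x\in K$ such that $\int_{B_r(x)}|\nabla u|^2>r/k$ for some $r<\delta$. By Vitali's lemma it is covered by discs $5B_i$, where the $B_i$ are disjoint, have radii $r_i<\delta$, and satisfy
$$\sum r_i\le k\int_{\bigcup B_i}|\nabla u|^2 .$$
It follows that $|\bigcup B_i|\le Ck\delta$, and hence $\mathcal H^1_\infty(E(k,\delta))\to0$ as $\delta\to0$. By Lemma \ref{BKK}, we can choose $\delta_k$ so that $\bigcup_k\psi(E(k,\delta_k))$ has arbitrarily small measure. Removing these levels ensures a).

Property c) holds after removing another small set of levels, by the weak type maximal inequality for the image of $\omega|_K$ under $\psi$. We do this for $K=\overline B_l$, $l\in\mathbb N$, with summable losses. We also remove the critical values of $\psi$, using Lemma \ref{BKK}, and let $G$ range over compact subsets exhausting what remains.

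By a) and Poincar\'e's inequality, the means of $u$ over $B_r(x)$ converge at rate $r^{1/2}$, uniformly on $\Gamma$. The inequalities of Sobolev and Morrey then give the estimates in b). In particular $\psi$ is differentiable on the compact set $\Gamma$, so $u\ne0$ there. The complement of $\Omega$ has positive density at each of its points, whence $\Gamma\subset\Omega$.

To prove d), choose coordinates such that $x=0$ and $u(0)=(U,0)$ with $U\in[a,1/a]$, and let $c=\psi(0)$. By b), there is $r_0>0$, independent of the point, such that
$$|\psi(y)-c+Uy_2|\le a|y|/4\qquad\text{on }B_{2r_0}.$$
It suffices to consider small $r$. Take cut-off functions $\eta\in C_c^\infty(B_{2r_0})$ and $\chi\in C_c^\infty(\R)$, with $\eta=1$ on $B_{r_0}$ and $\chi=1$ on $[-2/a,2/a]$. Put $\chi_r=\chi((\psi-c)/r)$. On the strip $\{|y_1|<r\}$, the function $\eta\chi_r$ vanishes outside $B_{Cr}$, and it equals $1$ on $B_r$.

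Test the last equation in \eqref{N} with $\eta\chi_r\max(-1,\min(y_1/r,1))\in H^1$. Since $u\cdot\nabla\chi_r=0$, property c) for a larger compact set gives
$$\frac1r\int_{\{|y_1|<r\}}\eta\chi_rNu_1\le Cr .$$
Consequently, by b),
$$U\int_{B_r}N\le Cr^2+\|N\|_{L^4(B_{Cr})}\|u-u(0)\|_{L^{4/3}(B_{Cr})}\le Cr^2 .\qedhere$$
\end{proof}

\begin{proposition}\label{key}
If $G$ is as in Lemma \ref{levels}, then $\theta(\psi^{-1}(G))=0$.
\end{proposition}

\begin{proof}
Fix $0\le\rho\in C_c^\infty(\Omega)$, a compact neighbourhood $K'$ of $\supp\rho$ and a compact neighbourhood $K\subset\Omega$ of $K'$. Put $\Gamma=K\cap\psi^{-1}(G)$. Constants may depend on these objects. They depend on the small parameter $h$ only when written $C_h$.

\smallskip
\emph{Step 1: Bands.} Let $I_h$ be the union of the open intervals $(\min(G\cap J),\max(G\cap J))$, where $J$ ranges over the intervals $[jh,(j+1)h]$, $j\in\mathbb Z$, that meet $G$. Both $\partial I_h$ and $G\setminus I_h$ are finite subsets of $G$. Put
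$$O=\psi^{-1}(I_h),\qquad d(x)=\dist(x,\R^2\setminus O).$$
By Lemma \ref{levels} c) and the compactness of $G$,
\begin{equation}\label{sets}
\omega(\Gamma\setminus O)=0,\qquad\omega((K\cap O)\setminus\Gamma)\to0\quad\text{as }h\to0 .
\end{equation}
Also $\sup_{K'}d\to0$. Otherwise $\psi$ would be constant on a disc centred at a point of $\Gamma$, contrary to Lemma \ref{levels} b).

For $x\in K'\cap O$ and small $h$, a nearest point $x^*\in\partial O$ thus lies in $\Gamma$. The expansion of $\psi$ at $x^*$ shows that $|\psi(x)-\psi(x^*)|\le Cd(x)$. It also shows that $\psi(B_{d(x)}(x))$ contains the interval of radius $ad(x)/2$ about $\psi(x)$. Therefore
\begin{equation}\label{dist}
d(x)\approx\dist(\psi(x),\R\setminus I_h)\le h,\qquad x\in K'\cap O .
\end{equation}

\smallskip
\emph{Step 2: Regularization.} Take a Whitney decomposition of $O$ into squares $Q$ of side $r_Q$. We choose it so fine that $d\approx r_Q$ on $Q^*=20Q$, that the squares $Q^*$ have bounded overlap, and that $2Q'\subset Q^*$ whenever $2Q'$ meets $2Q$. Let $\eta_Q\in C_c^\infty(2Q)$ be the usual partition of unity. Let $p_Q$ be the affine function for which $\psi-p_Q$ and its gradient have mean zero on $Q$. On $O$ define
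$$\tp=\sum_Q\eta_Qp_Q,\qquad\tu=\np\tp,\qquad w=\psi-\tp .$$
From now on we consider only squares for which $2Q$ meets $\supp\rho$. We write
$$E_Q=\|\nabla u\|_{L^2(Q^*)},\qquad\omega_Q=\omega(Q^*)\ge r_Q^2+E_Q^2 .$$
The Poincar\'e and Sobolev inequalities give, on $2Q$, for $1\le k\le3$ and $0\le j\le2$,
\begin{equation}\label{whit}
|\nabla^k\tu|\le Cr_Q^{-k}E_Q,\qquad\|\nabla^jw\|_{L^2(2Q)}\le Cr_Q^{2-j}E_Q,\qquad|w|\le Cr_QE_Q .
\end{equation}
For small $h$, each $Q^*$ lies in $K'$ and in a disc $B_{Cr_Q}(x^*)$ with $x^*\in\Gamma$. By Lemma \ref{levels}, there are numbers $\ve_h\to0$ such that
\begin{equation}\label{small}
r_Q\le Ch,\qquad E_Q^2\le\ve_hr_Q,\qquad\int_{Q^*}N\le Cr_Q^2,\qquad\sup_{2Q}|\tu-u(x^*)|\le Cr_Q^{1/2}.
\end{equation}
In particular $a/2\le|\tu|\le2/a$ on $2Q$, and $\tu\to u$ uniformly on $\Gamma\cap O\cap\supp\rho$.

\smallskip
\emph{Step 3: The test function.} For $\delta>0$ choose $\gamma\in C_c^\infty(I_h)$ with $0\le\gamma\le1$ and $|\gamma^{(k)}|\le C\delta^{-k}$. We require $\gamma=0$ within distance $\delta$ of $\R\setminus I_h$, and $\gamma=1$ beyond distance $3\delta$. Set
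$$\chi=\gamma(\tp),\qquad\vp=\frac{\rho\chi}{|\tu|^2},$$
both extended by zero outside $O$. By \eqref{dist}--\eqref{small}, $\dist(\tp,\R\setminus I_h)\approx r_Q$ on $2Q$. Hence $\vp\in C_c^\infty(\Omega\cap O)$.

Let $\mathcal Q_\delta$ consist of the squares for which $\chi$ is not constant on $2Q$. They have $r_Q\approx\delta$. Since $\partial I_h$ is a finite subset of $G$, Lemma \ref{levels} c) gives
\begin{equation}\label{layer}
\sum_{Q\in\mathcal Q_\delta}\omega_Q+\omega\big(O\cap\supp\rho\cap\{\chi\ne1\}\big)\le C_h\delta .
\end{equation}
We fix $\delta=\delta(h)\le1$ with $C_h\delta^{1/4}\le h$. Define $\beta_Q=1+E_Q/r_Q$, and add $\delta^{-1}$ to this number if $Q\in\mathcal Q_\delta$. Then
\begin{equation}\label{phi}
|\nabla^k\vp|\le C\beta_Qr_Q^{1-k}\quad\text{on }2Q,\quad 1\le k\le3,\qquad\beta_Qr_Q\le C .
\end{equation}
By \eqref{whit}, the functions $\vp w$ and $\rho\chi w$ are bounded in $H^2$ and tend to zero uniformly. So they tend to zero weakly in $H^2$. Moreover, $\nabla^2(\rho\chi w)-\rho\chi\nabla^2w\to0$ in $L^2$, by \eqref{whit} and \eqref{layer}. Together with \eqref{sets}, this shows that as $h\to0$,
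\begin{equation}\label{conv}
\begin{gathered}
\ell(\vp w)\to0,\qquad\chi\to1_\Gamma\ \text{ in }L^1(\supp\rho;\omega),\\
\rho\chi\nabla\tu\rightharpoonup\rho1_\Gamma\nabla u\ \text{ in }L^2 .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 4: Cancellation of the stretching term.} Let $\bt=\tu/|\tu|$, $\bn=\bt^\perp$ and $A=\nabla(\vp\tu)$. Since $\dv\tu=0$ and $\tu\cdot\nabla\chi=0$,
\begin{gather*}
\bt\cdot A\bt-\bn\cdot A\bn=\frac{\tu\cdot\nabla(|\tu|^2\vp)}{|\tu|^2}=\chi\frac{\tu\cdot\nabla\rho}{|\tu|^2},\\
\bt\cdot A\bn+\bn\cdot A\bt=|\tu|\,b,\qquad b:=\bn\cdot\nabla\vp+\frac{2\vp}{|\tu|}\,\bt\cdot D(\tu)\bn .
\end{gather*}
The measure $S$ is symmetric and trace-free, and $|\tu|\,\bt\otimes\bn=\Phi_0(\tu)$. Hence \eqref{aligned} gives
$$\langle S,A\rangle=\int\chi\frac{\tu\cdot\nabla\rho}{|\tu|^4}\,\tu\otimes\tu:dS-\int b\,\frac{z\cdot u^\perp}{|u|}+\big\langle S,b\,(\Phi_0(\tu)-\Phi_0(u))\big\rangle .$$
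Resolving $z$ along $\bt$ and $\bn$, we also find
$$b\,z\cdot\bn-z\cdot\nabla\vp=\frac{\chi}{|\tu|^4}\,z\cdot\big(2\rho D(\tu)\tu-(\tu\cdot\nabla\rho)\tu\big).$$
Thus \eqref{rel} takes the form
\begin{multline}\label{band}
\int\frac{\rho\chi}{2|\tu|^2}\,dM-\int\chi\frac{\tu\cdot\nabla\rho}{|\tu|^4}\big(\tu\otimes\tu:dS+z\cdot\tu\,dx\big)\\
+\int\frac{2\rho\chi}{|\tu|^4}\,z\cdot D(\tu)\tu\le\ell(\vp w)+\mathcal R,
\end{multline}
where
$$\mathcal R=\big\langle S,\,b\,(\Phi_0(\tu)-\Phi_0(u))-\nabla(w\np\vp)\big\rangle+\int b\,z\cdot\Big(\bn-\frac{u^\perp}{|u|}\Big).$$

We claim that $\mathcal R\to0$. On $2Q$ we have $|b|+r_Q|\nabla b|\le C\beta_Q$. Multiply the function paired with $S$ by $\eta_Q$. By \eqref{whit} and \eqref{phi}, the gradient of this product has $L^2$-norm at most $C\beta_QE_Q$, and \eqref{loc} applies. For the last integral, we use $|\bn-u^\perp/|u||\le C|u-\tu|$ and
$$\int_Q|z||u-\tu|\le\omega_Q^{1/2}\|N\|_{L^4(K)}^{1/2}\|u-\tu\|_{L^{8/3}(Q)}\le C\omega_Q^{1/2}r_Q^{3/4}E_Q\le C\omega_Q^{1/2}r_Q^{5/4}.$$
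Altogether,
$$|\mathcal R|\le C\sum_Q\beta_Q\big(\omega_QE_Q+\omega_Q^{1/2}r_Q^{5/4}\big).$$
By \eqref{small} and $r_Q+E_Q\le2\omega_Q^{1/2}$, the part $1+E_Q/r_Q$ of $\beta_Q$ contributes at most $C(\ve_h+h^{1/4})\omega(K)$. By \eqref{layer}, the part $\delta^{-1}$ contributes at most $C\delta^{-3/4}\sum_{\mathcal Q_\delta}\omega_Q\le Ch$. This proves the claim.

\smallskip
\emph{Step 5: The limit $h\to0$.} The first two integrals in \eqref{band} converge, by \eqref{conv} and the uniform convergence of $\tu$ on $\Gamma$. In the third, by \eqref{alg} and \eqref{small}, the part outside $\Gamma$ is bounded by
$$C\sum_Q\frac{E_Q}{r_Q}\Big(\int_QN\Big)^{1/2}\omega(Q\setminus\Gamma)^{1/2}\le C\,\omega((K\cap O)\setminus\Gamma)^{1/2}\to0 .$$
Lemma \ref{levels} d) shows that $N\le C$ almost everywhere on $\Gamma$, so $z\in L^2(\Gamma)$. The part on $\Gamma$ therefore converges by \eqref{conv}. Using the first identity in \eqref{aligned}, we arrive at
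\begin{multline*}
\int_\Gamma\frac{\rho-u\cdot\nabla\rho}{|u|^2}\,d\theta\\
+\int_\Gamma\Big(\rho\,\frac{\tr\sigma-2}{|u|^2}+\frac{4\rho\,z\cdot D(u)u}{|u|^4}-(u\cdot\nabla\rho)\frac{\tr\sigma}{|u|^2}\Big)dx\le0 .
\end{multline*}
The function $\psi$ is constant along paths. By \eqref{cancel}, the second integral is thus $-\int H'$, where $H=1_G(\psi)\rho\tr\sigma/|u|^2$. Both $H$ and $H'$ are integrable, so it vanishes by \eqref{mean}. The Radon measure $\Lambda=1_G(\psi)|u|^{-2}\theta$ therefore satisfies
$$\int\rho\,d\Lambda\le\int u\cdot\nabla\rho\,d\Lambda .$$

Since $\psi^{-1}(G)\subset\Omega$ is closed in $\R^2$, this holds for all $0\le\rho\in C_c^\infty(\R^2)$. Take $\rho=\zeta(x/L)^2$, where $\zeta\in C_c^\infty(\R^2)$ equals $1$ on $B_1$. The Cauchy--Schwarz inequality gives $\int\rho\,d\Lambda\le CL^{-2}\theta(\Omega)$. Letting $L\to\infty$, we conclude that $\Lambda=0$.
\end{proof}

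By Lemma \ref{levels} and Proposition \ref{key}, $\theta$ is carried by $\psi^{-1}(Z)$ for a null set $Z$. On $\psi^{-1}(Z)$ we have $\nabla\psi=0$ almost everywhere. To prove that $\theta$ is singular, it thus suffices to show that it has density zero at almost every point of $\Omega\cap\{u=0\}$.

Almost every such point, which we take as the origin, is a density point of $\{u=0\}$ with
$$\omega(B_r)=O(r^2),\qquad\|\nabla u\|_{L^2(B_r)}=o(r).$$
Put $w=\psi-\psi(0)$. Poincar\'e's inequality on dyadic discs gives $\|u\|_{L^2(B_r)}=o(r^2)$ and $m_r:=\sup_{B_r}|w|=o(r^2)$. It also gives $\int_{B_R}(|\nabla u|+|u|/R)\le CR^2$ for all $R>0$. Let $w_m$ be the truncation of $w$ at $\pm m$, and let $\zeta$ be a cut-off function between $B_R$ and $B_{2R}$. Then
\begin{equation}\label{trunc}
\int_{B_R\cap\{|w|\le m\}}|u|^2\le-\int w_m\dv(\zeta\nabla w)\le CmR^2 .
\end{equation}

The map $Y(s)$ fixes almost every point of $\{u=0\}$, and $|\nabla Y|^2\ge2$. By Lemma \ref{VG}, it maps $B_r$ into $B_{R(s)}$, where $R(s)^2=C\int_{B_{2r}}|\nabla Y(s)|^2$. It also preserves $w$ and Lebesgue measure. So \eqref{N} and \eqref{trunc} yield
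$$\int_{B_r}N\le Cm_r\int_0^\infty e^{-s}R(s)^2\,ds=Cm_r\int_{B_{2r}}\tr\sigma=o(r^4).$$
By \eqref{alg}, $\int_{B_r}|z|=o(r^3)$.

Now use \eqref{rel} with $\tp=\psi(0)$ and a standard cut-off function $\vp$ between $B_{r/2}$ and $B_r$. We have $\|\nabla^2(w\np\vp)\|_{L^2}=o(1)$ and $\|\nabla^2(\vp w)\|_{L^2}=o(r)$. The term containing $S$ is $o(r^2)$ by \eqref{loc}, and so is the term containing $z$. Since $\|g\|_{L^{3/2}(B_r)}=O(r^{4/3})$, also $\ell(\vp w)=o(r^2)$. Hence $\theta(B_{r/2})=o(r^2)$, and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
We keep the variables \eqref{norm}. Let $u$ be $C^1$ on an open set $U\subset\Omega$. In \eqref{rel}, let $\tp$ run through mollifications of $\psi$, and use \eqref{aligned}. The absolutely continuous terms cancel, by \eqref{mean} with $H=\vp(\tr\sigma-2)$. What remains is
\begin{equation}\label{strand}
\int(\vp-u\cdot\nabla\vp)\,d\theta\le2\int\vp\,\be\cdot D(u)\be\,d\theta,\qquad0\le\vp\in C^1_c(U).
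\end{equation}
Where $u\neq0$, the choice $\vp=\rho/|u|^2$ proves the first assertion.

Now assume the hypotheses of the second assertion. The matrices $\nabla u(x)$ at zeros of $u$ form a compact family. So there are $\mu<1/2$ and $t_0>0$, with $\mu\ge0$, such that $\exp(t_0\nabla u(x))$ has operator norm less than $e^{\mu t_0}$ at all these zeros. By continuity, $|u(X(t_0,x))|\le e^{\mu t_0}|u(x)|$ whenever $|u(x)|$ is small enough. As $u$ is bounded, iteration gives $|u\circ X(t)|\le Ce^{\mu t}|u|$ for $t\ge0$.

The first assertion, tested with $\rho\circ X(t)$, gives $\int\rho\,d\Lambda\le e^{-t}\int\rho\circ X(t)\,d\Lambda$ for $0\le\rho\in C^1_c(\{u\ne0\})$. Letting $\rho$ increase to $|u|^2$, we obtain
$$\theta(\{u\ne0\})\le Ce^{(2\mu-1)t}\theta(\Omega)\to0\qquad(t\to\infty).$$
So $\theta$ is carried by $\{u=0\}$, and \eqref{strand} gives $\be\cdot D(u)\be\ge1/2$ $\theta$-almost everywhere.

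Suppose that $\theta\ne0$. Zeros of $u$ with $\det\nabla u\ne0$ are isolated, and $\theta$ has no atoms. At $\theta$-almost every point, $\nabla u$ is therefore nonzero and nilpotent. After a rotation, $\partial_2u_1$ is its only nonzero entry, and a nonzero tangent measure $\theta_*$ of $\theta$ at a typical such point is supported on the line $\{x_2=0\}$. Since $\theta$ is singular, the blow-up of \eqref{mom} is $(\be\cdot\nabla)(\be^\perp\cdot\nabla)\theta_*=0$. The coefficient of $\partial_2^2$ must then vanish, that is, $\be_1\be_2=0$. This gives $\be\cdot D(u)\be=0$, a contradiction.
\end{proof}

\end{document}
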